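\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\def\la{\langle}
\def\ra{\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\begin{center}
{\Huge The case for asymptotic freedom}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\begin{abstract}\noindent
Patrascioiu and Seiler argued that the two-dimensional $O(N)$ models with $N\ge3$ are governed by a non-Gaussian fixed point. The recent proofs of a mass gap rule out a finite critical temperature, but do not by themselves determine how the coupling runs in the continuum limit. We prove a logarithmic bound on this running for every $N\ge3$ and every smooth invariant nearest neighbor action. If $1/\bar g^2(\ell)$ is the largest twist stiffness of a cell of size $\ell$, and $\xi$ is the correlation length, then $1/\bar g^2(\ell)\ge c\ln(\xi/\ell)-1$. The constant $c>0$ is independent of the action, the lattice spacing and $N$. A second inequality, for the stiffness averaged over equilibrium boundary spins, excludes every fixed point with finite stiffness and correlated block spins.
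\end{abstract}

\section{Introduction}

Asymptotic freedom (AF) says that a suitably defined coupling tends to zero at distances much shorter than the correlation length. The two-dimensional $\sigma$ models are the traditional testing ground for this idea. We consider unit vectors $s(x)\in\R^N$, $N\ge3$, on $\Z^2$, with Gibbs factor $e^{-H}$, where
\begin{equation}
H=\sum_{\la xy\ra}U\big(s(x)\cdot s(y)\big).
\end{equation}
Here $U$ is any smooth function on $[-1,1]$. The standard action is $U(t)=-\beta t$. The correlation length of a Gibbs state is given by
\begin{equation}
\xi^{-1}=-\limsup_{|x|\to\infty}\frac{1}{|x|_\infty}\ln|\la s(0)\cdot s(x)\ra| .
\end{equation}
Perturbation theory \cite{Pol,BZ} predicts, for the running coupling at distance $\ell$,
\begin{equation}\label{PT}
\frac1{\bar g^2(\ell)}\sim\frac{N-2}{2\pi}\,\ln\frac{\xi}{\ell}\qquad(1\ll\ell\ll\xi).
\end{equation}

Seiler's review \cite{Sei} collects the evidence for a different picture: $\xi$ diverges at finite $\beta$, and the running coupling has a nonzero ultraviolet limit. The first half of this picture has now been disproved for the standard action \cite{OAI,DHY,Li}. The second half is a separate question. It concerns the regime $\xi\to\infty$ with $\ell/\xi$ small and fixed, and an estimate whose constants depend on $\beta$ is of no use there. Moreover, a fixed point missed by the standard action might be reached by another one.

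We prove two inequalities which involve only renormalized quantities and hold with the same constants for all $U$. They are stated in Section 2 and compared with earlier work in Section 3. The proofs, in Sections 4--7, use no expansion and no correlation inequality.

Throughout, $c$ and $C$ denote positive universal constants. In particular they do not depend on $N$, $U$ or $\ell$.

\section{Lattice construction of the running coupling}

Let $T_1,T_2,T_3$ generate the rotations of the first three spin components, with $[T_1,T_2]=T_3$ and cyclically. For a real function $f$ of position, the local rotation $e^{-tfT_a}$ acts on $s(x)$ by $e^{-tf(x)T_a}$. Put
\begin{equation}
(X^a_fF)(s)=\frac{d}{dt}F\big(e^{-tfT_a}s\big)\Big|_{t=0}.
\end{equation}
Then $[X^1_f,X^2_h]=X^3_{fh}$ and cyclically, while $X^a_f$ and $X^a_h$ commute.

Let $\ell\in\{2,4,8,\dots\}$. The lines $x_1\in\ell\Z$, $x_2\in\ell\Z$ and $x_1\pm x_2\in\ell\Z$ cut the plane into closed triangles $\Delta$ of area $|\Delta|=\ell^2/4$. We call them {\it $\ell$-cells}, and we call the lattice sites on the lines the {\it $\ell$-frame}. Each $2\ell$-cell is a union of $\ell$-cells.

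No bond crosses one of these lines. So we can write $H=\sum_\Delta H_\Delta$, giving weight $\frac12$ to a bond on the common side of two cells. The free energy of a cell with boundary spins $\eta$ is
\begin{equation}
F_\Delta(\eta)=-\ln\int e^{-H_\Delta}\prod_{x\in{\rm int}\,\Delta}ds(x).
\end{equation}
It is smooth and invariant under global rotations. We measure its stiffness in two ways.

\begin{itemize}
\item {\it The maximal stiffness.} For $f\in C^2(\Delta)$ let
$\|f\|_\Delta=\max\big(\sup_\Delta|\nabla f|,\ \ell\sup_\Delta|\nabla^2f|\big)$, and define
\begin{equation}\label{K}
K(\ell)=\frac1{\bar g^2(\ell)}=\sup\ \frac{(X^a_f)^2F_\Delta(\eta)}{|\Delta|}\,.
\end{equation}
The supremum runs over $\ell$-cells $\Delta$, boundary spins $\eta$, indices $a$, and twists with $\|f\|_\Delta\le1$. This is a coupling of Schr\"odinger functional type \cite{LNWW}, except that we maximize over the boundary values.

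\item {\it The mean stiffness.} Fix a Gibbs state $\la\cdot\ra$ invariant under $O(N)$ and all lattice symmetries. Such states exist by averaging. Define
\begin{equation}
k(\ell)=\frac1{2|\Delta|}\sum_{\mu=1,2}\big\la(X^3_{x_\mu})^2F_\Delta\big\ra\ \le K(\ell).
\end{equation}
This is the helicity modulus \cite{FBJ} of a cell whose boundary spins are frozen in an equilibrium configuration.
\end{itemize}

We also need a dimensionless measure of order. Let $n_0$ and $n_1$ be the directions of the total spin in the closed squares $[0,\ell]^2$ and $[0,\ell]^2+(3\ell,0)$, and put $\Gamma(\ell)=\la n_0\cdot n_1\ra$.

\begin{theorem}\label{T1}
There is a universal constant $A$ such that the following holds for all $N\ge3$, $U$ and $\ell$.
\begin{itemize}
\item[(a)] $K$ is nonincreasing, and $K(2^n\ell)\le\frac12K(\ell)$ whenever $n\ge A\max(1,K(\ell))$.
\item[(b)] Let $\lambda=\ell\,e^{A(1+K(\ell))}$. In the square $[-R,R]^2$, with arbitrary fixed boundary spins, every spin component satisfies $|\la s^i(0)\ra|\le Ae^{-R/\lambda}$.
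\end{itemize}
Consequently every Gibbs state obeys $|\la s(0)\cdot s(x)\ra|\le NAe^{-|x|_\infty/\lambda}$, and
\begin{equation}\label{main}
\boxed{\ \frac1{\bar g^2(\ell)}\ \ge\ \frac1A\,\ln\frac\xi\ell\ -\ 1\ }
\end{equation}
\end{theorem}

\begin{theorem}\label{T2}
For all $N\ge3$, $U$ and $\ell$, the function $k$ is nonnegative and nonincreasing, and
\begin{equation}\label{step}
\boxed{\ k(\ell)\,\big[k(\ell)-k(16\ell)\big]\ \ge\ \frac{c}{N^2}\,\Gamma(\ell)^2\ }
\end{equation}
Consequently $k(\ell)^2\ge cN^{-2}\sum_{i\ge0}\Gamma(16^i\ell)^2$.
\end{theorem}

Neither bound mentions the cutoff, so both pass to continuum limits.

\begin{itemize}
\item {\it AF.} Take any sequence of actions with $\xi\to\infty$, and let $\ell/\xi\to z<e^{-A}$. Then
\[
\limsup\ \bar g^2(\ell)\le\frac{A}{\ln(1/z)-A}\,,
\]
which tends to $0$ as $z\to0$.

\item {\it A mass gap in physical units.} Suppose instead that the scale is set by holding $\bar g^2(L)=u>0$ fixed while $L\to\infty$. Then $L/\xi\ge e^{-A(1+1/u)}$, uniformly in the cutoff.

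\item {\it No fixed point.} At a fixed point, the limits of $k$ and $\Gamma$ are independent of the scale. By (\ref{step}), either $\Gamma=0$ or $k=\infty$. More generally, the mean coupling $1/k$ tends to zero at short distances in every continuum limit in which $\Gamma$ stays away from zero there.
\end{itemize}

The logarithm in (\ref{main}) is of the right order. For the standard action, the second derivative of each bond term in (\ref{K}) is at most $\beta$, so $K\le2\beta$ by (\ref{sub}) below. In the periodic state, the Fourier transform of the two-point function obeys the infrared bound $\hat G(p)\le CN/(\beta|p|^2)$ \cite{FSS}. Any decay bound of the form in Theorem \ref{T1} also gives $\hat G(p)\le CN\lambda^2$. Since $\hat G$ has mean $1$ over the Brillouin zone, these bounds force $\ln\lambda\ge c\beta/N-\ln(CN)$. So for fixed $N$ the exponent of $\lambda$ cannot be made sublinear in $K$. It also follows that, for fixed $N$ and large $\beta$, $K(\ell)$ is of order $\beta$ throughout the range $\ln\ell\le c\beta/N$.

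\section{Earlier arguments}

\begin{itemize}
\item Patrascioiu and Seiler \cite{PS98,PS02} bounded the correlator of the Noether current by $(2\beta/N)\la s(x)\cdot s(y)\ra$, with $x,y$ neighbors. Hence a finite critical $\beta$ would be incompatible with AF. The same expression is the bare term in $k$. The converse is what we address here: a divergent bare stiffness does not by itself prevent the renormalized one from staying bounded.

\item Exponential decay at all $\beta$ for the standard action was proved by OpenAI \cite{OAI}, using the noncommutativity of rotations, and by Ding, Huang and Yang \cite{DHY}, using loop soups. Li \cite{Li} gave a short proof, and cites a further one based on the stiffness \cite{NLSM}. Oshikawa \cite{Osh} obtained faster than power-law decay for the $\R P^2$ model. The decay rates in \cite{OAI,DHY,Li,Osh} are stated with constants depending on $\beta$.

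\item For the standard action, OpenAI has also constructed the massive continuum limit for $N=3$ \cite{OAI3} and found sharp mass bounds for $N=4$ \cite{OAI4}. For those two models this gives information that we do not recover. We know of no earlier cutoff independent bound such as (\ref{main}) or (\ref{step}) for $N\ge5$ or for general actions.

\item The closest precedent for our method is \cite{Li}. There the stiffness of the standard $O(3)$ model with aligned boundary spins is shown to be monotone in the scale, and its decrement is used to prove that it tends to zero. That argument relies on correlation inequalities and on bounds in terms of the bare $\beta$. The use of a monotone quantity together with its decrement is also familiar from quantitative homogenization \cite{AKM}. The new ingredient here is the exact identity in Lemma \ref{L1}, which bounds the decrement from below without reference to the bare action.
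\end{itemize}

\section{Reasons for the flow}

\begin{itemize}
\item {\it Subdivision.} Let $B$ be a larger cell, or a square made of $\ell$-cells. Put $V=\sum_{\Delta\subset B}F_\Delta$, the sum being over $\ell$-cells. Given the spins $\eta$ on $\partial B$, the frame spins inside $B$ have a density proportional to $e^{-V}$. We write $\E_\eta$ for expectations in $B$ with this boundary condition.

For a cell $B$ we have $e^{-F_B}=\int e^{-V}$. Rotating the integration variables together with $\eta$ gives, for any $f$,
\begin{equation}\label{sub}
(X^a_f)^2F_B=\E_\eta\,(X^a_f)^2V-\Var_\eta\,(X^a_fV).
\end{equation}
The same formula holds with $H_B$ in place of $V$. Since $\|f\|_\Delta\le\|f\|_B$, it shows that $K$ is nonincreasing. For linear twists we introduce
\[
\tau_\Delta=\sum_{a,\mu}(X^a_{x_\mu})^2F_\Delta,\qquad
D_{a\mu}=X^a_{x_\mu}V-\E_\eta X^a_{x_\mu}V .
\]
The loss of stiffness between the two scales is then
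\begin{equation}\label{loss}
\delta_B(\eta):=\sum_{a,\mu}\E_\eta D_{a\mu}^2=\E_\eta\sum_{\Delta\subset B}\tau_\Delta-\tau_B\ \ge0 .
\end{equation}

\item {\it Integration by parts.} If $h$ vanishes on $\partial B$, invariance of the a priori measure gives
\begin{equation}\label{ibp}
\E_\eta X^a_hG=\E_\eta[G\,X^a_hV].
\end{equation}
Here $G$ need only be bounded and boundedly differentiable along the flow of $X^a_h$. In particular,
\begin{equation}\label{pos}
\sum_{\Delta\subset B}\E_\eta(X^a_h)^2F_\Delta=\E_\eta(X^a_hV)^2\ge0 .
\end{equation}

\item {\it Splines.} By a {\it spline} we mean a $C^1$ function that is a polynomial of degree at most $2$ on each $\ell$-cell. Given a function $u$, replace it on each square of the lattice $\ell\Z^2$ by its value at the center. Average the resulting step function over the diamond $|y_1-x_1|+|y_2-x_2|\le\ell$, and call the result $Qu(x)$.

Then $Qu$ is a spline, being a combination of translates of the Zwart--Powell element \cite{Zw}. The value $Qu(x)$ depends only on $u$ within distance $2\ell$ of $x$, and $Q$ reproduces affine functions. Taylor's formula therefore gives
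\begin{equation}\label{approx}
|\nabla(Qu-u)|\le C\ell\sup|\nabla^2u|,\qquad|\nabla^2Qu|\le C\sup|\nabla^2u| .
\end{equation}
\end{itemize}

The nonabelian symmetry enters through the following lemma. It says that a response to twists about one axis requires a loss of stiffness about the other two.

\begin{lemma}\label{L1}
Let $\psi$ be a spline and $h_\mu=\partial_\mu\psi$. Then
\begin{equation}\label{id}
2X^3_\psi V=\sum_\mu\big(X^1_{h_\mu}X^2_{x_\mu}-X^2_{h_\mu}X^1_{x_\mu}\big)V .
\end{equation}
If $\psi$ and $\nabla\psi$ vanish on $\partial B$, then
\begin{equation}\label{weak}
2\,\E_\eta[G\,X^3_\psi V]=\sum_\mu\E_\eta\big[D_{2\mu}Y_{1\mu}-D_{1\mu}Y_{2\mu}\big],
\end{equation}
where $Y_{a\mu}=G\,X^a_{h_\mu}V-X^a_{h_\mu}G$.
\end{lemma}

\begin{proof}
It suffices to prove (\ref{id}) for a single $F=F_\Delta$. On $\Delta$ write
\[
\psi=\psi_0+\sum_\mu b_\mu x_\mu+\tfrac12\sum_{\mu,\nu}b_{\mu\nu}x_\mu x_\nu,\qquad b_{\mu\nu}=b_{\nu\mu}.
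\]
Global invariance means $X^a_1F=0$. Hence $X^1_1X^2_fF=X^3_fF$ and $X^2_1X^1_fF=-X^3_fF$. The constant part $b_\mu$ of $h_\mu$ thus contributes $2\sum_\mu b_\mu X^3_{x_\mu}F$ to the right side of (\ref{id}). By the symmetry of $b_{\mu\nu}$, the linear part contributes
\[
\sum_{\mu,\nu}b_{\mu\nu}\,[X^1_{x_\nu},X^2_{x_\mu}]F=\sum_{\mu,\nu}b_{\mu\nu}X^3_{x_\mu x_\nu}F .
\]
The two contributions add up to $2X^3_\psi F$.

If $h_\mu=0$ on $\partial B$, then $X^a_{h_\mu}$ annihilates functions of $\eta$. So in (\ref{id}) we may replace $X^b_{x_\mu}V$ by $D_{b\mu}$. Multiplying by $G$ and using (\ref{ibp}) gives (\ref{weak}).
\end{proof}

\section{The case for AF: absence of a fixed point}

We prove Theorem \ref{T2}.

\begin{itemize}
\item By the symmetries of the state, for every $a$ and every $p\in\R^2$,
\[
\la(X^a_{p\cdot x})^2F_\Delta\ra=|\Delta|\,(\alpha p_\parallel^2+\gamma p_\perp^2),\qquad\alpha+\gamma=2k(\ell).
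\]
The components of $p$ refer to the hypotenuse of $\Delta$. We claim that $\alpha,\gamma\ge0$.

Apply (\ref{pos}) to continuous functions that are affine on each cell. The pyramid over one square of $\ell\Z^2$ gives $\gamma\ge0$. Next take the function equal to $(-1)^{i+j}$ at $(i\ell,j\ell)$ for $|i|,|j|<n$, and to $0$ at all other corners of cells. Except on $O(n)$ cells, its gradient is parallel to the hypotenuse. Letting $n\to\infty$ gives $\alpha\ge0$.

Thus $k\ge0$. Moreover, every continuous cellwise affine $h$ vanishing on $\partial B$ satisfies
\begin{equation}\label{fisher}
\la(X^a_hV)^2\ra\le2k(\ell)\int_B|\nabla h|^2 .
\end{equation}
By (\ref{loss}), $k$ is nonincreasing.

\item In units of $\ell$, let $B$ be the $16\ell$-cell with corners $(0,0)$, $(16,0)$, $(8,8)$. Let $\psi=Qu$, where $u$ is the indicator function of $[6,9]\times[1,4]$. Then $\psi$ and $\nabla\psi$ vanish outside the interior of $[5,10]\times[0,5]$, a square contained in $B$. Also $\psi=1$ on $S_0=[7,8]\times[2,3]$, and $\psi=0$ on $S_1=S_0+(3,0)\subset B$.

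By translation invariance we may take $n_0,n_1$ to be the block spins of $S_0,S_1$. Let $G$ be the conditional expectation of $n_0\cdot T_3n_1$ given the frame spins, so that $|G|\le1$. The functions $h_\mu$ vanish on $S_0\cup S_1$, hence $X^a_{h_\mu}G=0$. The flow of $X^3_\psi$ rotates $S_0$ rigidly and fixes $S_1$. Therefore
\[
\la G\,X^3_\psi V\ra=\la X^3_\psi G\ra=-\la T_3n_0\cdot T_3n_1\ra=-\frac2N\,\Gamma(\ell).
\]

\item Average (\ref{weak}) over $\eta$, and use the Schwarz inequality and (\ref{fisher}):
\[
\frac{16\,\Gamma(\ell)^2}{N^2}\le\la\delta_B\ra\sum_{a=1,2}\sum_\mu\la(X^a_{h_\mu}V)^2\ra\le\la\delta_B\ra\,\frac{Ck(\ell)}{\ell^2}\,.
\]
By (\ref{loss}), $\la\delta_B\ra=6|B|\,[k(\ell)-k(16\ell)]$, and $|B|=64\ell^2$. This proves (\ref{step}). Its left side is at most $k(\ell)^2-k(16\ell)^2$, so summing over scales gives the last assertion. \hfill$\Box$
\end{itemize}

\section{The case for AF: the logarithm}

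Inequality (\ref{step}) gives a loss of order $1/k$ per scale. The logarithm in (\ref{main}) requires a loss of order $1$. We obtain it by choosing for $G$ in (\ref{weak}) a likelihood ratio instead of a block spin.

The quantities $(X^a_f)^2F_\Delta/|\Delta|$ and $\delta_B/|B|$ are unchanged when lengths and twists are rescaled by the same factor. So we may always use the size of a cell as the unit of length.

\begin{lemma}\label{L2}
Use $\ell$ as the unit of length. Let $B$ be an $M\ell$-cell, and let $K>0$ satisfy $K\ge K(\ell)$. Let $\psi$ be a spline with $\|\psi\|_\Delta\le1$ for all $\Delta\subset B$, and with $\psi=\nabla\psi=0$ on $\partial B$. Then for every $\eta$,
\begin{equation}
\E_\eta(X^3_\psi V)^2\le C_M\,K\left(\frac{\delta_B(\eta)}{\min(1,K)}\right)^{1/6},
\end{equation}
where $C_M$ depends only on $M$.
\end{lemma}

\begin{proof}
Write $\E=\E_\eta$ and $\kappa=16K|B|$. Let $f$ be continuous, zero on $\partial B$, and such that $\|f\|_\Delta\le4$ on each cell. Then $(X^a_f)^2V\le\kappa$ for all configurations. Put
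\[
\Phi_t=e^{-tfT_a},\qquad j=X^a_fV,\qquad R_t=e^{V-V\circ\Phi_t}.
\]
Since $\Phi_t$ preserves $\eta$ and the a priori measure,
\begin{equation}\label{change}
\E[R_t\,(G\circ\Phi_t)]=\E G,\qquad\text{in particular}\quad\E R_t=1 .
\end{equation}
The function $t\mapsto\ln R_t+\kappa t^2/2$ is convex, and at $t=0$ it has value $0$ and slope $-j$. Hence
\begin{equation}\label{conv}
R_t\ge e^{-tj-\kappa t^2/2},\qquad R_t^2\le e^{\kappa t^2}R_{2t}.
\end{equation}
Taking expectations, we get
\begin{equation}\label{mom}
\E e^{-tj}\le e^{\kappa t^2/2},\qquad\|j\|_4\le C\sqrt\kappa,\qquad\E R_t^2\le e^{\kappa t^2}.
\end{equation}

From now on take $f=\psi$ and $a=3$. Then $\E j=0$, and $m:=\E j^2\le\kappa$ by (\ref{pos}). We may assume $m>0$. Choose
\[
t=\varepsilon\,\frac{(m/\kappa)^2}{\sqrt{\max(1,\kappa)}}\,,
\]
with a small universal $\varepsilon\le1$. Then $t\le1$ and $\kappa t^2\le1$. We apply (\ref{weak}) with $G=R_t$.

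{\it The left side of (\ref{weak}).} By (\ref{conv}), the function $w=R_t-1+tj+\kappa t^2/2$ is nonnegative. Thus $\|w\|_1=\kappa t^2/2$, while $\|w\|_2\le Ct\sqrt\kappa$ by (\ref{mom}). H\"older's inequality gives
\[
|\E[wj]|\le\|w\|_1^{1/2}\|w\|_2^{1/2}\|j\|_4\le Ct\kappa\,(t\sqrt\kappa)^{1/2}\le C\sqrt\varepsilon\,tm .
\]
Since $\E[R_tj]=-tm+\E[wj]$, we can fix $\varepsilon$ so that $|\E[R_tj]|\ge tm/2$.

{\it The right side of (\ref{weak}).} For $b=1,2$ we have
\[
Y_{b\mu}=R_t\,X^b_{h_\mu}(V\circ\Phi_t)=R_t\,(W\circ\Phi_t),\qquad W=X^1_{f_1}V+X^2_{f_2}V .
\]
Here $f_1,f_2$ are $h_\mu\cos t\psi$ and $h_\mu\sin t\psi$, up to order and signs. They vanish on $\partial B$ and have $\|f_i\|_\Delta\le4$, so $\|W\|_4\le C\sqrt\kappa$ by (\ref{mom}). Next, $R_t\circ\Phi_{-t}=1/R_{-t}$. Using (\ref{change}), (\ref{conv}) and (\ref{mom}) in turn,
\[
\E Y_{b\mu}^2=\E[W^2/R_{-t}]\le e^{\kappa t^2/2}\,\|e^{-tj}\|_2\,\|W\|_4^2\le C\kappa .
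\]

Thus (\ref{weak}) gives $tm\le C\sqrt{\kappa\delta_B}$. Inserting the value of $t$, we find $\delta_B\ge c\min(1,\kappa)(m/\kappa)^6$, which is the claim.
\end{proof}

Definition (\ref{K}) bounds second derivatives from above only. After averaging, they are also bounded from below.

\begin{lemma}\label{L3}
Let $\Delta\subset B$ be an $\ell$-cell at distance at least $\ell$ from $\partial B$. Let $\|\cdot\|$ be defined like $\|\cdot\|_\Delta$, but with suprema over the $\ell$-neighborhood of $\Delta$. Then
\[
|\E_\eta X^a_fX^a_hF_\Delta|\le CK(\ell)\,|\Delta|\,\|f\|\,\|h\| .
\]
\end{lemma}

\begin{proof}
The form is symmetric, so by polarization we may take $h=f$. The upper bound is (\ref{K}). For the lower bound, subtract a constant so that $f$ vanishes at a point of $\Delta$; this does not change $(X^a_f)^2F_\Delta$. Multiply $f$ by a smooth cutoff which equals $1$ on $\Delta$ and is supported in the neighborhood. Apply (\ref{pos}) to the product. Only boundedly many other cells contribute, and by (\ref{K}) each contributes at most $CK(\ell)|\Delta|\,\|f\|^2$.
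\end{proof}

The lemma applies to a spline as well, by continuing its restriction to $\Delta$ as a polynomial.

\medskip\noindent{\it Proof of Theorem \ref{T1}(a).}
Let $K=K(\ell)$; by monotonicity we may assume $K>0$. Let $M$ be a large power of $2$ and $J$ a positive integer, both to be chosen. Put $\ell_i=M^i\ell$ and $L=M\ell_J$, so that $K(\ell_i)\le K$ for all $i$.

Fix an $L$-cell $B$, boundary spins $\eta$, and a twist $\varphi$ with $\|\varphi\|_B\le1$. By symmetry it is enough to bound $(X^3_\varphi)^2F_B(\eta)$. Let $B^\circ$ be the union of the $\ell_J$-cells in $B$ at distance at least $\ell_J$ from $\partial B$. Then $|B\setminus B^\circ|\le C|B|/M$.

\begin{itemize}
\item {\it A scale with small loss.} For $0\le i\le J$, let $\theta_i$ be the sum of $\E_\eta\tau_\Delta$ over the $\ell_i$-cells in $B^\circ$. Lemma \ref{L3} gives $|\theta_i|\le CK|B|$. Hence, by (\ref{loss}), there is an $i<J$ with
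\begin{equation}\label{pigeon}
\sum_{B'\subset B^\circ}\E_\eta\,\delta_{B'}=\theta_i-\theta_{i+1}\le\frac{CK|B|}{J}\,.
\end{equation}
The sum runs over the $\ell_{i+1}$-cells $B'$, each subdivided into $\ell_i$-cells $\Delta$. From now on $\ell_i$ is the unit of length, so $L\ge M^2$. Write $q_\Delta(f)=\E_\eta(X^3_f)^2F_\Delta$.

\item {\it Replacing the twist by corrugations.} Fix $B'\subset B^\circ$, and let $p$ be the gradient of $\varphi$ at some point of $B'$. For $\Delta\subset B'$ we have $\|\varphi-p\cdot x\|\le C/M$. So Lemma \ref{L3} gives
\[
q_\Delta(\varphi)=q_\Delta(p\cdot x)+O(K/M).
\]

Choose a smooth cutoff $0\le\chi\le1$ which vanishes outside $B'$ and within distance $3$ of $\partial B'$. We require that $\chi=1$ at all points of $B'$ at distance at least $M^{3/4}$ from $\partial B'$, and that $|\nabla^r\chi|\le CM^{-3r/4}$ for $r=1,2$. Following Nash's use of corrugations \cite{Nash}, put
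\[
u_1=\sqrt M\,\chi\cos\frac{p\cdot x}{\sqrt M}\,,\qquad
u_2=\sqrt M\,\chi\sin\frac{p\cdot x}{\sqrt M}\,.
\]
Then $|\nabla u_r|\le C$, $|\nabla^2u_r|\le CM^{-1/2}$, and
\[
\sum_{r=1,2}\nabla u_r\otimes\nabla u_r=\chi^2\,p\otimes p+M\,\nabla\chi\otimes\nabla\chi=\chi^2\,p\otimes p+O(M^{-1/2}).
\]

The splines $\psi_r=Qu_r$ vanish near $\partial B'$. Pick a point $x_\Delta$ in each cell. By (\ref{approx}), $\psi_r$ differs on $\Delta$ from $\nabla u_r(x_\Delta)\cdot x$ by a polynomial of seminorm $O(M^{-1/2})$. Lemma \ref{L3} therefore gives
\[
\sum_rq_\Delta(\psi_r)=\chi(x_\Delta)^2\,q_\Delta(p\cdot x)+O(KM^{-1/2}).
\]
Only a fraction $O(M^{-1/4})$ of the cells in $B'$ have $\chi(x_\Delta)\ne1$. Summing over $\Delta$ and using (\ref{pos}) in $B'$, we obtain
\begin{equation}\label{corr}
\sum_{\Delta\subset B'}q_\Delta(\varphi)\le\sum_r\E_\eta(X^3_{\psi_r}V_{B'})^2+CKM^{-1/4}|B'| ,
\end{equation}
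where $V_{B'}=\sum_{\Delta\subset B'}F_\Delta$.

\item {\it Conclusion.} Apply Lemma \ref{L2} to $\psi_r/C$, conditionally on the spins on $\partial B'$. By the concavity of $t^{1/6}$ and (\ref{pigeon}),
\[
\sum_{B'\subset B^\circ}\sum_r\E_\eta(X^3_{\psi_r}V_{B'})^2\le C_MK|B|\left(\frac{\max(1,K)}{J}\right)^{1/6}.
\]
Each cell outside $B^\circ$ has $q_\Delta(\varphi)\le K|\Delta|$. So (\ref{sub}) and (\ref{corr}) yield
\[
\frac{(X^3_\varphi)^2F_B(\eta)}{|B|}\le\frac1{|B|}\sum_{\Delta\subset B}q_\Delta(\varphi)\le K\left[\frac{C}{M^{1/4}}+C_M\left(\frac{\max(1,K)}{J}\right)^{1/6}\right].
\]
Fix a universal $M$ for which the first term in the bracket is at most $\frac14$. The second is then at most $\frac14$ for some $J\le C\max(1,K)$. Hence $K(L)\le K/2$, with $\log_2(L/\ell)\le C\max(1,K)$. \hfill$\Box$
\end{itemize}

\section{The case for AF: percolation}

It remains to turn a small stiffness into a mass gap. A general action has no Wolff representation, so we embed a discrete spin model by a different route.

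We use the disagreement percolation bound of van den Berg and Maes \cite{BM}, which reads as follows. Consider a Markov field with finitely many states on a finite graph. Let $p_v$ be the largest total variation distance between two conditional laws of the variable at $v$ given its neighbors. Open the interior sites independently with probabilities $p_v$. Then, for any two boundary conditions, the total variation distance between the laws at a given site is at most the probability that an open path joins this site to the boundary.

\begin{lemma}\label{L4}
There is a universal $K_*>0$ with the following property. If $K(\ell)\le K_*$, then $|\la s^1(0)\ra|\le e^{4-R/\ell}$ in the square $\Lambda=[-R,R]^2$, for all boundary spins.
\end{lemma}

\begin{proof}
Use $\ell$ as the unit of length, so that the corners of the mesh squares form $\Z^2$. By conditioning on a smaller square, it suffices to prove the bound $e^{3-R}$ for integers $R\ge4$. Let $V=\sum_{\Delta\subset\Lambda}F_\Delta$.

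The group $SU(2)$ acts on the spins through the rotations generated by $T_1,T_2,T_3$. Let $Z\subset SU(2)$ be the cyclic group of order $4$ generated by a lift $z_0$ of $e^{\pi T_3}$. Note that $z_0$ reverses the sign of $s^1$.

\begin{itemize}
\item {\it Interpolation.} To each $\omega\in Z^{\Z^2}$ we assign a smooth map $g_\omega:\R^2\to SU(2)$ with $g_\omega(v)=\omega_v$.

For each $z\in Z$ fix a smooth path from $1$ to $z$ which is constant near its ends, taking the constant path for $z=1$. On the edge from $v$ to $v'=v+e_\mu$, let $g_\omega$ be $\omega_v$ times the path to $\omega_v^{-1}\omega_{v'}$. Extend it to a thin neighborhood of the edge, constantly in the transverse direction. Since $SU(2)$ is simply connected, each unit square can then be filled in smoothly. We make one choice of filling for each $Z$-orbit of corner values, and extend it by left multiplication.

Thus $g_{z\omega}=zg_\omega$, and on each unit square $g_\omega$ depends only on the four corner values.

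\item {\it Local rotations are cheap.} Let $\mathcal U_v$ be the set of maps $g_{\omega'}g_\omega^{-1}$, where $\omega$ and $\omega'$ differ only at sites $v'$ with $|v'-v|_\infty\le1$. This set is finite, and up to translation it is universal. Each $u\in\mathcal U_v$ equals $1$ outside the square $P_v=v+[-2,2]^2$ and near its boundary.

Since $\pi_2(SU(2))=0$, the map $u$ is smoothly homotopic to $1$ through maps with the same property. Cut the homotopy into small steps, and use the coordinates $e^{t_1T_1}e^{t_2T_2}e^{t_3T_3}$ near the identity. This writes $u$ as a finite product of maps $e^{fT_a}$, with $f$ smooth and supported inside $P_v$.

Now let $P_v\subset\Lambda$, and condition on all spins outside the interior of $P_v$. By (\ref{pos}) and (\ref{K}), one factor $e^{fT_a}$ changes the conditional law of the frame spins, in total variation, by at most $\E|X^a_fV|\le C\sqrt{K(\ell)}$. Adding up the factors,
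\[
\E\big|e^{V(s)-V(us)}-1\big|\le C\sqrt{K(\ell)}\,.
\]

Fix a small $\varepsilon>0$. Call $v$ {\it bad} if $|V(us)-V(s)|>\varepsilon/2$ for some $u\in\mathcal U_v$. This event depends only on the spins in $P_v$. By Markov's inequality, we can choose $K_*$, depending only on $\varepsilon$, so that its conditional probability is always at most $\varepsilon$.

\item {\it The embedded model.} Draw the frame spins $s$ from the Gibbs measure. Independently, draw uniform variables $\omega_v\in Z$ at the interior sites of $\Lambda$, and put $\omega_v=1$ elsewhere. Let $\sigma=g_\omega^{-1}s$.

Given $\sigma$, the law of $\omega$ is proportional to $e^{-V(g_\omega\sigma)}$. This is a Markov field on $\Z^2$ with diagonal neighbors included. Its interaction is invariant under $\omega\mapsto z\omega$.

We have $s^1(0)=\pm\sigma^1(0)$, with the sign determined by $\omega_0$. Changing the boundary value of $\omega$ from $1$ to $z_0$ reverses the expectation of this sign. By \cite{BM}, the conditional expectation of $s^1(0)$ given $\sigma$ is therefore bounded in modulus by the probability of an open path from $0$ to the boundary, with parameters $p_v=p_v(\sigma)$.

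Let $P_v\subset\Lambda$, and suppose $v$ is not bad. Then changing $\omega$ arbitrarily at $v$ and its eight neighbors keeps $V(g_\omega\sigma)$ within $\varepsilon/2$ of $V(s)$. So each conditional law at $v$ gives every element of $Z$ probability at least $e^{-\varepsilon}/4$. Hence
\[
p_v\le\varepsilon+{\bf 1}\{v\text{ is bad}\}.
\]

\item {\it Counting paths.} An open path to the boundary begins with a self-avoiding path of $n=R-3$ sites, each with $P_v\subset\Lambda$. There are at most $8^n$ such paths. Each contains at least $n/49$ sites at mutual sup-distance at least $4$. Conditioning successively on the complements of their squares, we see that the product of $p_v$ over these sites has expectation at most $(2\varepsilon)^{n/49}$. Therefore
\[
|\la s^1(0)\ra|\le8^n(2\varepsilon)^{n/49}\le e^{-n}
\]
for a small universal $\varepsilon$. \qedhere
\end{itemize}
\end{proof}

\noindent{\it Proof of Theorem \ref{T1}(b).}
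Apply part (a) repeatedly. The $i$th halving takes at most $C\max(1,2^{-i}K(\ell))$ doublings of the scale, and at most $C+\log_2(1+K(\ell))$ halvings bring the stiffness below $K_*$. So $K(\ell')\le K_*$ for some $\ell'\le\ell\,e^{C(1+K(\ell))}$. Lemma \ref{L4} at the scale $\ell'$ gives (b) for $s^1$, after enlarging $A$. The other components follow by rotating the boundary spins.

For the two-point function, condition on the spins outside the interior of $[-R,R]^2$, with $R=|x|_\infty$. This gives $\xi\le\lambda$, which is (\ref{main}). \hfill$\Box$

\section{What is settled, and what is not?}

For all $N\ge3$ and all smooth nearest neighbor actions, the coupling (\ref{K}) vanishes at least logarithmically at short distances, uniformly in the cutoff. A fixed point with correlated block spins and finite mean stiffness, of the kind envisaged in \cite{Sei}, cannot be reached by any tuning of such an action. The following points remain open.

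\begin{itemize}
\item The bounds are one-sided. We have not constructed a continuum limit, nor shown that $K$ or $k$ stays finite in it. The constant $1/A$ is not the one-loop coefficient in (\ref{PT}). For the mean stiffness, Theorem \ref{T2} gives only the square root of the expected logarithm, and it needs correlated block spins.

\item Our couplings are defined with fixed boundary spins. We have not compared them nonperturbatively with the coupling $L/\xi(L)$ of \cite{LWW}, which is the one measured in the work reviewed in \cite{Sei}.

\item The sharp `cut action' of \cite{Sei} is not smooth and is not covered. Neither are the polyhedral models, which have no continuous symmetry. Lemma \ref{L1} rests on a continuous global symmetry, and we know no analogue of it in four-dimensional Yang--Mills theory.
\end{itemize}

\begin{thebibliography}{99}
\bibitem{Sei} E.~Seiler, {\it The case against asymptotic freedom}, arXiv:hep-th/0312015.
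\bibitem{Pol} A.~M.~Polyakov, Phys.\ Lett.\ B {\bf 59} (1975) 79.
\bibitem{BZ} E.~Br\'ezin and J.~Zinn-Justin, Phys.\ Rev.\ B {\bf 14} (1976) 3110.
\bibitem{OAI} OpenAI, {\it Exponential decay in two-dimensional classical $O(n)$ models}, preprint, September 2026, github.com/openai/math.
\bibitem{DHY} J.~Ding, F.~Huang and P.~Yang, {\it Exponential decay for the two-dimensional Heisenberg model}, arXiv:2611.04908.
\bibitem{Li} R.~Li, {\it A short proof of exponential decay in two-dimensional $O(N)$ models}, arXiv:2612.44513.
\bibitem{LNWW} M.~L\"uscher, R.~Narayanan, P.~Weisz and U.~Wolff, Nucl.\ Phys.\ B {\bf 384} (1992) 168.
\bibitem{FBJ} M.~E.~Fisher, M.~N.~Barber and D.~Jasnow, Phys.\ Rev.\ A {\bf 8} (1973) 1111.
\bibitem{FSS} J.~Fr\"ohlich, B.~Simon and T.~Spencer, Commun.\ Math.\ Phys.\ {\bf 50} (1976) 79.
\bibitem{PS98} A.~Patrascioiu and E.~Seiler, Phys.\ Rev.\ E {\bf 57} (1998) 111, arXiv:hep-lat/9703016.
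\bibitem{PS02} A.~Patrascioiu and E.~Seiler, J.\ Stat.\ Phys.\ {\bf 106} (2002) 811, arXiv:hep-th/0011199.
\bibitem{NLSM} NLSM community, {\it Exponential spin decay in the planar $O(n)$ model}, notes, December 2026, as cited in \cite{Li}.
\bibitem{Osh} M.~Oshikawa, {\it Faster-than-power-law decay of order parameter correlations in the two-dimensional $\R P^2$ model}, arXiv:2610.41256.
\bibitem{OAI3} OpenAI, {\it The canonical massive continuum limit of the two-dimensional $O(3)$ model}, preprint, October 2026, github.com/openai/math.
\bibitem{OAI4} OpenAI, {\it Sharp mass bounds for the two-dimensional $O(4)$ model} and {\it Exact mass asymptotics for the two-dimensional $O(4)$ lattice model}, preprints, 2026, github.com/openai/math.
\bibitem{AKM} S.~Armstrong, T.~Kuusi and J.-C.~Mourrat, {\it Quantitative Stochastic Homogenization and Large-Scale Regularity}, Springer, 2019.
\bibitem{Zw} P.~B.~Zwart, SIAM J.\ Numer.\ Anal.\ {\bf 10} (1973) 665.
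\bibitem{Nash} J.~Nash, Ann.\ Math.\ {\bf 60} (1954) 383.
\bibitem{BM} J.~van den Berg and C.~Maes, Ann.\ Probab.\ {\bf 22} (1994) 749.
\bibitem{LWW} M.~L\"uscher, P.~Weisz and U.~Wolff, Nucl.\ Phys.\ B {\bf 359} (1991) 221.
\end{thebibliography}
\end{document}
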